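\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\numberwithin{equation}{section}

\def\SSS{\mathfrak S} \def\VB{{\rm VB}} \def\VP{{\rm VP}} \def\KB{{\rm KB}}
\def\EVB{\widehat{\rm VB}} \def\Aut{{\rm Aut}} \def\Out{{\rm Out}}
\def\dist{{\rm dist}} \def\Z{\mathbb Z} \def\R{\mathbb R}
\def\GS{\mathcal S} \def\CC{\mathcal C} \def\PP{\mathcal P}

\title{Quasi-isometric rigidity of virtual braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\VB_n$ be the virtual braid group on $n \ge 4$ strands.
We prove that every quasi-isometry of $\VB_n$ is at bounded distance from an automorphism, and that every injective homomorphism from a finite index subgroup of $\VB_n$ to $\VB_n$ is the restriction of an automorphism.
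For $n \ge 5$ the first statement extends to quasi-isometric embeddings.
As corollaries we determine the groups quasi-isometric to $\VB_n$, the abstract commensurator of $\VB_n$, and the automorphism groups of all its finite index subgroups, including the virtual pure braid group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Dyer--Grossman \cite{DyGr} proved that the braid group $B_n$ has only one non-trivial outer automorphism.
Stronger forms of rigidity came later from the mapping class group of a punctured sphere, which contains $B_n$ modulo its center as a finite index subgroup.
For that group, the injective homomorphisms defined on finite index subgroups were classified by Bell--Margalit \cite{BeMa}, the quasi-isometries by Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} (see also Hamenst\"adt \cite{Ham}), and the quasi-isometric self-embeddings by Bowditch \cite{Bow}.
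The group $B_n$ itself is not rigid in these senses: its center makes its abstract commensurator very large (see Leininger--Margalit \cite{LeMa}).

The virtual braid groups $\VB_n$ are the counterparts of the braid groups in Kauffman's virtual knot theory \cite{Kau}.
For $n \ge 5$, Bellingeri--Paris \cite{BePa} classified the endomorphisms of $\VB_n$ and deduced that $\VB_n$ is co-Hopfian and that $\Out(\VB_n) \simeq \Z/2\Z \times \Z/2\Z$.
They left the case $n=4$ open (see Dekimpe--Gon\c{c}alves--Ocampo \cite{DGO} for characteristic subgroups in that case).
Their argument starts from the copy of the symmetric group $\SSS_n$ inside $\VB_n$.
It therefore does not apply to finite index subgroups such as the virtual pure braid group $\VP_n$, nor to maps that are not homomorphisms.

We show here that $\VB_n$ is as rigid as a mapping class group, and so is more rigid than $B_n$. We prove that each of the following maps comes from an automorphism:
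\begin{itemize}
\item[(1)] a quasi-isometry of $\VB_n$, for $n \ge 4$,
\item[(2)] a quasi-isometric embedding of $\VB_n$ into itself, for $n \ge 5$,
\item[(3)] an injective homomorphism from a finite index subgroup of $\VB_n$ to $\VB_n$, for $n \ge 4$.
\end{itemize}
It follows that a finitely generated group quasi-isometric to $\VB_n$ is, modulo a finite normal subgroup, a finite index subgroup of $\Aut(\VB_n)$.
We also obtain $\Out(\VP_n)$ and $\Out(\VB_4)$.
To our knowledge none of these statements was known.

Like Bellingeri--Paris we work in the finite index Artin subgroup $\KB_n$ of $\VB_n$, but we make no use of torsion.
The quasi-isometries of Artin groups have been studied mostly for right-angled groups (Bestvina--Kleiner--Sageev \cite{BKS1}, Huang \cite{Hua}) and in dimension two (Huang--Osajda \cite{HuOs}, Huang--Osajda--Vaskou \cite{HOV}).
The group $\KB_n$ has dimension $n-1$ and is not right-angled.
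It contains $(n-1)!$ standard copies of the affine braid group of type $\tilde A_{n-1}$, each of finite index in the mapping class group of a sphere with $n+2$ punctures.
We call their cosets \emph{pieces}.
The proof rests on two facts.
First, every top-dimensional cycle of $\KB_n$ splits as a sum of cycles supported in pieces, which forces a coarse embedding to send pieces to pieces.
The theorems on mapping class groups quoted above then apply to each piece.
Second, the pieces through a given point overlap so tightly that these local maps must be restrictions of a single one.

The use of top-dimensional cycles to control quasiflats is due to Kleiner--Leeb \cite{KlLe}, Bestvina--Kleiner--Sageev \cite{BKS2} and Huang \cite{Hua}.
Branching flats are exploited in Bowditch \cite{Bow} and Bader--Bensaid--Petyt \cite{BBP}.
The plan of recognizing rigid subgroups and then studying how they are glued is in the spirit of Mosher--Sageev--Whyte \cite{MSW} and Crisp \cite{Cri}.

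The bound $n \ge 4$ is optimal.
Indeed, $\KB_3$ is the free product of two affine braid groups, hence has infinitely many outer automorphisms.
We do not settle (2) for $n=4$, because the form of Bowditch's theorem that we use requires at least seven punctures.

Section \ref{sec2} contains the statements of the three theorems and the proofs of their corollaries.
Section \ref{sec3} collects what we need on $\KB_n$, on mapping class groups and on a cube complex of Godelle--Paris.
The two facts above are proved in Sections \ref{sec4} and \ref{sec5}, and the theorems in Section \ref{sec6}.

\section{Definitions and statements}\label{sec2}

The group $\VB_n$ has generators $\sigma_1, \dots, \sigma_{n-1}, \tau_1, \dots, \tau_{n-1}$ and relations $\tau_i^2=1$ and
\begin{gather*}
\sigma_i \sigma_j = \sigma_j \sigma_i\,, \quad \tau_i \tau_j = \tau_j \tau_i\,, \quad \tau_i \sigma_j = \sigma_j \tau_i \quad \text{if } |i-j| \ge 2\,,\\
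\sigma_i \sigma_j \sigma_i = \sigma_j \sigma_i \sigma_j\,, \quad \tau_i \tau_j \tau_i = \tau_j \tau_i \tau_j\,, \quad \tau_i \tau_j \sigma_i = \sigma_j \tau_i \tau_j \quad \text{if } |i-j| = 1\,.
\end{gather*}
We identify $\langle \tau_1, \dots, \tau_{n-1} \rangle$ with $\SSS_n$.
The subgroups $\VP_n$ and $\KB_n$ are the kernels of the retractions $\VB_n \to \SSS_n$ given by $\sigma_i \mapsto \tau_i$ and by $\sigma_i \mapsto 1$, respectively.

Following \cite{BePa}, let $\zeta_1, \zeta_2$ be the commuting involutions of $\VB_n$ that fix every $\tau_i$ and satisfy $\zeta_1(\sigma_i) = \tau_i \sigma_i \tau_i$ and $\zeta_2(\sigma_i) = \sigma_i^{-1}$.
We set
\[
\EVB_n = \VB_n \rtimes \langle \zeta_1, \zeta_2 \rangle\,, \qquad \langle \zeta_1, \zeta_2 \rangle \simeq \Z/2\Z \times \Z/2\Z\,.
\]
We give $\VB_n$ the word metric defined by the elements $\sigma_i$, $\tau_i \sigma_i \tau_i$ and $\tau_i$.
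Then $\EVB_n$ acts isometrically on $\VB_n$ by $(\beta,\zeta)(x) = \beta\, \zeta(x)$.
This map is at bounded distance from the automorphism $x \mapsto \beta\, \zeta(x) \beta^{-1}$.

Two maps to a metric space are \emph{close} if the distance between them is bounded.
A subset is \emph{near} another if it lies in a bounded neighborhood of it.
A map $f$ is a \emph{coarse embedding} if there are non-decreasing \emph{control functions} $\kappa_-, \kappa_+$, tending to infinity, such that
\[
\kappa_-(\dist(x,y)) \le \dist(f(x),f(y)) \le \kappa_+(\dist(x,y)) \quad \text{for all } x,y\,.
\]
An injective homomorphism between finitely generated groups is an example.
If one can take $\kappa_-(r) = r/\lambda - \lambda$ and $\kappa_+(r) = \lambda r + \lambda$, then $f$ is a \emph{$\lambda$-quasi-isometric embedding}.
It is a \emph{$\lambda$-quasi-isometry} if in addition its image is $\lambda$-dense.

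\begin{thm}\label{thm2_1}
Let $n \ge 4$ and $\lambda \ge 1$.
There exists $D = D(n,\lambda)$ such that every $\lambda$-quasi-isometry $f : \VB_n \to \VB_n$ is at distance at most $D$ from an element of $\EVB_n$.
No other element of $\EVB_n$ is close to $f$.
\end{thm}

\begin{thm}\label{thm2_2}
Let $n \ge 5$, $n \ge m \ge 2$ and $\lambda \ge 1$.
There exists $D = D(n,\lambda)$ such that, if $f : \VB_n \to \VB_m$ is a $\lambda$-quasi-isometric embedding, then $m=n$ and $f$ is at distance at most $D$ from an element of $\EVB_n$.
\end{thm}

\begin{thm}\label{thm2_3}
Let $n \ge 4$, let $K$ be a finite index subgroup of $\VB_n$, and let $\psi : K \to \VB_n$ be an injective homomorphism.
There is a unique $\Phi \in \EVB_n$ such that $\psi(k) = \Phi k \Phi^{-1}$ for all $k \in K$.
\end{thm}

\begin{corl}\label{corl2_4}
Let $n \ge 4$ and let $\Gamma$ be a finitely generated group quasi-isometric to $\VB_n$.
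Then there is a homomorphism $\Gamma \to \EVB_n$ with finite kernel and finite index image.
\end{corl}

\begin{proof}
Let $u : \Gamma \to \VB_n$ be a quasi-isometry with quasi-inverse $\bar u$.
The maps $f_\gamma(x) = u(\gamma\, \bar u(x))$, $\gamma \in \Gamma$, are $\lambda$-quasi-isometries for a single $\lambda$, and $f_{\gamma \gamma'}$ is close to $f_\gamma \circ f_{\gamma'}$.
Let $\Phi_\gamma \in \EVB_n$ be given by Theorem \ref{thm2_1} for $f_\gamma$.
By uniqueness, $\gamma \mapsto \Phi_\gamma$ is a homomorphism.
The distance between $\Phi_\gamma(u(1))$ and $u(\gamma)$ is bounded independently of $\gamma$.
Hence the kernel is finite and $\VB_n$ is near an orbit of the image.
Since $\EVB_n$ acts with finite stabilizers, the image has finite index.
\end{proof}

\begin{corl}\label{corl2_5}
Let $n \ge 4$.
\begin{itemize}
\item[(1)] The quasi-isometry group, the abstract commensurator and the automorphism group of $\VB_n$ are all isomorphic to $\EVB_n$. In particular, $\Out(\VB_n) \simeq \Z/2\Z \times \Z/2\Z$.
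\item[(2)] Every finite index subgroup $K$ of $\VB_n$ is co-Hopfian, and $\Aut(K)$ is the normalizer of $K$ in $\EVB_n$.
\item[(3)] $\Out(\VP_n) \simeq \Out(\KB_n) \simeq \SSS_n \times \Z/2\Z \times \Z/2\Z$.
\end{itemize}
\end{corl}

\begin{proof}
Part (1) and the description of $\Aut(K)$ follow from Theorems \ref{thm2_1} and \ref{thm2_3}.
The image of an injective endomorphism of $K$ is conjugate to $K$ in $\EVB_n$, hence has the same index, hence equals $K$.
Both retractions $\VB_n \to \SSS_n$ are invariant under $\zeta_1$ and $\zeta_2$.
So $\VP_n$ and $\KB_n$ are normal in $\EVB_n$, with quotient $\SSS_n \times \langle \zeta_1, \zeta_2 \rangle$.
\end{proof}

\section{Preliminaries}\label{sec3}

From now on $n \ge 4$, $d = n-1$ and $G = \KB_n$.
The following is due to Rabenda; see Bardakov--Bellingeri \cite{BaBe}.

\begin{prop}\label{prop3_1}
The group $G$ has a presentation with generating set $\GS = \{ \delta_{i,j} \mid 1 \le i \neq j \le n \}$, where $\delta_{i,i+1} = \sigma_i$, and relations
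\[
\delta_{i,j} \delta_{k,l} = \delta_{k,l} \delta_{i,j}\,, \qquad \delta_{i,j} \delta_{j,k} \delta_{i,j} = \delta_{j,k} \delta_{i,j} \delta_{j,k}\,,
\]
where distinct letters stand for distinct indices.
The group $\SSS_n$ acts by permuting the indices.
\end{prop}

So $G$ is an Artin group, with Coxeter matrix $(m_{s,t})$ say.
We give it the word metric defined by $\GS$.
We have $\zeta_1(\delta_{i,j}) = \delta_{j,i}$ and $\zeta_2(\delta_{i,j}) = \delta_{i,j}^{-1}$.
Set $Q = \SSS_n \times \langle \zeta_1, \zeta_2 \rangle$.
Then $\EVB_n = G \rtimes Q$ acts isometrically on $G$ by $(g,q)(x) = g\, q(x)$.
The map $\VB_n \to G$, $gw \mapsto g$, where $g \in G$ and $w \in \SSS_n$, is an equivariant quasi-isometry.
So we may study quasi-isometries in $G$ instead of $\VB_n$.

For $T \subset \GS$ let $G_T$ be the subgroup generated by $T$.
We write $T \setminus s$ for $T \setminus \{s\}$.

\begin{thm}[Van der Lek \cite{Lek}, Charney--Paris \cite{ChPa}]\label{thm3_2}
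The group $G_T$ is the Artin group of $(m_{s,t})_{s,t \in T}$, and its inclusion in $G$ is isometric.
Moreover, $G_T \cap G_{T'} = G_{T \cap T'}$.
\end{thm}

We view $\delta_{i,j}$ as an arrow from $i$ to $j$.
Then $m_{s,t} = \infty$ exactly when the distinct arrows $s,t$ have the same origin, have the same end, or are opposite.
A subset of $\GS$ is \emph{free of infinity} if it contains no such pair.
This means that it is a vertex-disjoint union of oriented paths and of oriented cycles of length at least $3$.
It is \emph{spherical}, that is, its Coxeter group is finite, if moreover it contains no cycle.
Let $\CC$ be the set of \emph{Hamiltonian cycles}, the oriented cycles of length $n$.
A \emph{piece} is a coset $xG_C$ with $x \in G$ and $C \in \CC$.

\begin{lem}\label{lem3_3}
\begin{itemize}
\item[(1)] A spherical subset has at most $n-1$ elements. If it has at least $n-2$ elements, then it lies in exactly one Hamiltonian cycle. If it has $n-1$ elements, then this cycle is the only larger free of infinity subset.
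\item[(2)] Each generator lies in $(n-2)!$ of the $(n-1)!$ Hamiltonian cycles. Two generators $s,t$ lie in a common one if and only if $m_{s,t} \neq \infty$.
\item[(3)] Every permutation of $\GS$ that preserves the Coxeter matrix is induced by an element of $\SSS_n \times \langle \zeta_1 \rangle$.
\end{itemize}
\end{lem}

\begin{proof}
A spherical subset with $n-r$ elements partitions the indices into $r$ paths, possibly of length zero.
For $r \le 2$ there is only one way to join them into a cycle.
This gives (1), and (2) is immediate.

For (3), consider the graph on $\GS$ whose edges are the pairs with $m_{s,t} = \infty$.
Two opposite arrows have no common neighbor.
So the maximal cliques with at least three vertices are the $n$ rows $\{ \delta_{i,j} \mid j \neq i \}$ and the $n$ columns $\{ \delta_{i,j} \mid i \neq j \}$.
Two of these cliques meet only if they are a row $i$ and a column $j$ with $i \neq j$, and then they meet in $\delta_{i,j}$.
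Their intersection graph is connected and bipartite.
Thus, after composing with $\zeta_1$ if needed, our permutation sends row $i$ to row $w(i)$ for some $w \in \SSS_n$.
It then sends column $i$ to column $w(i)$, so it is induced by $w$.
\end{proof}

We turn to mapping class groups, for which our reference is Farb--Margalit \cite{FaMa}.
Curves are essential and are taken up to isotopy.
For $k \ge 3$ let $\Sigma_k$ be the Riemann sphere with marked points $0$, $\infty$ and the $k$-th roots of unity.
Let $M_k$ be its extended mapping class group.
The roots of unity cut the unit circle into $k$ arcs, and we denote by $A_k \subset M_k$ the subgroup generated by the half twists along these arcs.
Let $\rho$ be the rotation of angle $2\pi/k$, and let $J_k$ be the finite group generated by $\rho$, $z \mapsto 1/z$ and $z \mapsto 1/\bar z$.

\begin{thm}[Kent--Peifer \cite{KePe}, Charney--Crisp \cite{ChCr}]\label{thm3_4}
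The group $A_k$, with these half twists as standard generators, is the Artin group of type $\tilde A_{k-1}$.
The orientation-preserving classes that fix $0$ and $\infty$ form the subgroup $A_k \rtimes \langle \rho \rangle$, and the stabilizer of $\{0,\infty\}$ in $M_k$ is $A_k \rtimes J_k$.
In particular, $A_k$ has finite index in $M_k$.
\end{thm}

\begin{thm}\label{thm3_5}
Let $k \ge 3$.
\begin{itemize}
\item[(1)] {\rm (Behrstock--Kleiner--Minsky--Mosher \cite[Theorem 1.1]{BKMM}.)} Every quasi-isometry of $M_k$ is close to a left multiplication.
\item[(2)] {\rm (Bowditch \cite{Bow}.)} If $k \ge 5$, then every quasi-isometric embedding $M_k \to M_k$ is close to a left multiplication.
\item[(3)] {\rm (Bell--Margalit \cite[Theorem 1]{BeMa}.)} Every injective homomorphism from a finite index subgroup of $M_k$ to $M_k$ is the restriction of an inner automorphism.
\end{itemize}
\end{thm}

For each cycle $C \subset \GS$ of length $k \ge 3$ we fix an identification of $G_C$ with $A_k$ that sends consecutive arrows to the half twists along consecutive arcs.
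For $s \in C$ let $c_s$ be the boundary of a regular neighborhood of the arc of $s$, so that $s^2$ is the Dehn twist about $c_s$.
Let $D_s$ be a regular neighborhood of the union of the other arcs, and let $\gamma_s = \partial D_s$.
The disc $D_s$ contains all the roots of unity, and $G_{C \setminus s}$ is the group of classes supported in $D_s$.
A \emph{facet} of $G_C$ is a coset $g G_{C \setminus s}$ with $g \in G_C$ and $s \in C$.

\begin{lem}\label{lem3_6}
Let $C$ be a cycle of length $k \ge 3$.
\begin{itemize}
\item[(1)] Let $s \in C$. If a facet is stabilized by a non-trivial power of each $r \in C \setminus s$, then this facet is $G_{C \setminus s}$.
\item[(2)] If $k=3$, then the common stabilizer in $G_C$ of two distinct facets is virtually cyclic.
\item[(3)] Let $\mu \in M_k$. Suppose that, for each $s \in C$, some non-trivial power of $\mu s \mu^{-1}$ lies in $G_C$ and stabilizes a facet. Then $\mu \in A_k \rtimes J_k$.
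\end{itemize}
\end{lem}

\begin{proof}
We assign to the facet $gG_{C \setminus t}$ the curve $g(\gamma_t)$.
This map is equivariant, and we claim that it is injective.
Suppose that $g(\gamma_t) = \gamma_s$, and write $\gamma_t = \rho^j(\gamma_s)$.
Then $g\rho^j$ preserves the orientation, the curve $\gamma_s$, and the points $0$ and $\infty$.
The complement of $D_s$ is a disc with these two marked points, so $g \rho^j$ can be supported in $D_s$.
Thus $g\rho^j \in G_{C \setminus s}$, whence $\rho^j = 1$, $t=s$ and $g \in G_{C \setminus s}$.

We use two standard facts.
A non-trivial power of the Dehn twist about a curve $c$ preserves only the curves disjoint from $c$ (including $c$).
If two disjoint curves of $\Sigma_k$ bound twice-marked discs, then these discs are disjoint or isotopic.

In (1), the curve of the facet is disjoint from the curves $c_r$, $r \neq s$.
These fill $D_s$, so the curve is $\gamma_s$.

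In (2), the two curves are distinct and both bound a disc with marked points $0$ and $\infty$, so they intersect.
They fill either $\Sigma_3$ or a four-holed sphere whose complement is a twice-marked disc.
Their common stabilizer is therefore virtually cyclic.

In (3), each $\mu(c_s)$ is disjoint from the curve of a facet.
So $\mu$ sends the two ends of the arc of $s$ either both into $\{0,\infty\}$ or both outside.
The arcs form a connected graph with at least three vertices, hence $\mu$ sends no root of unity into $\{0,\infty\}$.
We conclude by Theorem \ref{thm3_4}.
\end{proof}

Next we need a linear representation.
Let $V$ be the free Abelian group with basis $(e_s)_{s \in \GS}$, and let $V_T$ be the span of the $e_s$ with $s \in T$.
Let $\omega$ be the alternating form on $V$ such that $\omega(e_s,e_t)=1$ if $s = \delta_{i,j}$ and $t = \delta_{j,k}$ with $i \neq k$, and $\omega(e_s,e_t)=0$ if $m_{s,t} \neq 3$.
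The transvections $s(x) = x + \omega(e_s,x)e_s$ satisfy the relations of Proposition \ref{prop3_1}, so $G$ acts on $V$ preserving $\omega$.
For $C \in \CC$ the vector $\eta_C = \sum_{s \in C} e_s$ lies in the radical of $\omega$, hence is fixed by $G$.

A \emph{twist} is an element $a = g s^k g^{-1}$ with $g \in G$, $s \in \GS$ and $k \neq 0$.
It acts by $x \mapsto x + k\, \omega(ge_s,x)\, ge_s$.
Since $e_s$ is not in the radical, $a$ determines the primitive vector $[a] = ge_s$ up to sign.
The formula shows that, if $a$ and $b$ are twists with $\omega([a],[b]) \neq 0$, then no non-trivial powers of $a$ and $b$ commute.
Since $G_T$ acts trivially on $V/V_T$, it also gives
\begin{equation}\label{eq3_1}
a \in hG_Th^{-1} \quad \Longrightarrow \quad [a] \in hV_T\,.
\end{equation}

Finally, let $X$ be the cube complex whose vertices are the cosets $gG_T$ with $T$ free of infinity, and whose cubes are the intervals for inclusion.

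\begin{thm}[Godelle--Paris {\cite[Theorem 4.2 and Section 6]{GoPa}}]\label{thm3_7}
The cube complex $X$ is {\rm CAT(0)}.
\end{thm}

We use the combinatorial metric on the vertices of $X$, and we refer to Sageev \cite{Sag} for the standard properties of hyperplanes.
The \emph{rank} of $gG_T$ is $|T|$.
The pieces are vertices of maximal rank $n$.
An edge joins $gG_T$ to $gG_{T \cup \{t\}}$; we say that it has \emph{type} $t$ and goes \emph{up} in this direction.
Opposite edges of a square have the same type and the same direction.
So a hyperplane $H$ has a type, a lower half-space $H^-$ and an upper half-space $H^+$.
The action of $G$ preserves all these data.
Adjacent edges of a square have different types, so two hyperplanes of the same type do not cross.

\begin{lem}\label{lem3_8}
\begin{itemize}
\item[(1)] If $a \in G$ fixes two vertices, then it preserves every hyperplane that separates them and fixes pointwise every geodesic between them.
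\item[(2)] If $a \in G$ fixes a vertex $v$ and preserves a hyperplane $H$, then it fixes pointwise every shortest path from $v$ to the half-space of $H$ not containing $v$.
\item[(3)] Two distinct pieces are at distance at least $6$ in $X$.
\item[(4)] For each hyperplane $H$, of type $t$, there is a linear form $\ell_H : V \to \Z$ with the following properties. We have $\ell_H(\eta_C)=1$ whenever $t \in C \in \CC$, and $\ell_H([a])=0$ for every twist $a$ that preserves $H$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The separating hyperplanes of a given type do not cross, so they are linearly ordered, and $a$ preserves each of them.
A vertex on a geodesic from $v$ is determined by the hyperplanes that separate it from $v$.

(2) The half-space is convex, so it has a unique vertex closest to $v$.
This vertex is fixed by $a$, and we apply (1).

(3) The distance is even because the ranks are equal.
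By Lemma \ref{lem3_3}(1), a vertex of rank $n-1$ below a piece has no other vertex above it.
So a geodesic between two pieces starts with two steps down and ends with two steps up.
If it had length $4$, its midpoint would be a coset $gG_T$, with $T$ spherical and $|T|=n-2$, contained in both pieces.
This contradicts Lemma \ref{lem3_3}(1).

(4) Choose an edge dual to $H$, with lower end $hG_T$, and let $\ell_H(x)$ be the coefficient of $e_t$ in $h^{-1}x$.
Going from one dual edge to another through squares, we see that the coset $hG_{\GS \setminus t}$ depends only on $H$.
The group $G_{\GS \setminus t}$ does not change the coefficient of $e_t$, so $\ell_H$ depends only on $H$.
The first property holds because $G$ fixes $\eta_C$.
A twist fixes a vertex, so by (2) a twist that preserves $H$ fixes an edge dual to $H$.
The second property then follows from (\ref{eq3_1}).
\end{proof}

\section{From flats to pieces}\label{sec4}

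The aim of this section is the following.

\begin{prop}\label{prop4_1}
Let $C \in \CC$ and let $\varphi : G_C \to G$ be a coarse embedding.
Then $\varphi(G_C)$ is near exactly one piece.
In particular, no piece is near another piece.
\end{prop}

Let $\Omega$ be the universal cover of the Salvetti complex of $G$ (see \cite{Sal} and \cite[Section 3]{GoPa}).
It is a regular CW-complex with vertex set $G$, on which $G$ acts freely and cocompactly.
It has a cell $(g,T)$ of dimension $|T|$ for each $g \in G$ and each spherical $T$, and the faces of $(g,T)$ have the form $(h,T')$ with $h \in gG_T$ and $T' \subset T$.
So $\Omega$ has dimension $d$.
For a piece $Y = xG_C$, the cells $(g,T)$ with $g \in Y$ and $T \subset C$ form a subcomplex $\Omega_Y$, which is the universal cover of the Salvetti complex of $G_C$.
The complex $\Omega_Y$ is contractible by Charney--Peifer \cite{ChPe}, and $\Omega$ is contractible by Godelle--Paris \cite[Section 6]{GoPa}.

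All chains are cellular, with coefficients in $\Z/2\Z$.
A \emph{$d$-cycle} is a possibly infinite $d$-chain with zero boundary.

\begin{lem}\label{lem4_2}
Each $d$-cell of $\Omega$ lies in exactly one $\Omega_Y$.
If $z$ is a $d$-cycle, then the part $z_Y$ of $z$ that lies in $\Omega_Y$ is a $d$-cycle.
\end{lem}

\begin{proof}
By Lemma \ref{lem3_3}(1), each cell of dimension $d$ or $d-1$ lies in exactly one $\Omega_Y$.
So the chains $\partial z_Y$ have no cell in common, and their sum is zero.
\end{proof}

We use controlled chain maps as in Kapovich--Kleiner \cite{KaKl}.
Let $E$ and $E'$ be subcomplexes of $\Omega$, or products of a Euclidean space and a locally finite regular tree with their usual cubical structure.
Let $\varphi$ be a coarse embedding between their vertex sets.
A linear map between their finite chains is \emph{controlled by $\varphi$} if, for some $r$, it sends each cell to a chain supported in the $r$-neighborhood of the $\varphi$-image of its vertices.
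Such a map extends to infinite chains.
Suppose that $E'$ is contractible and has a cocompact group of isometric automorphisms.
Then finite reduced cycles of bounded diameter in $E'$ bound chains of bounded diameter.
Induction on the dimension of the cells gives the following.
\begin{itemize}
\item[(a)] The map $\varphi$ extends to a chain map $\varphi_\#$ controlled by $\varphi$, with $r$ depending only on $E'$, on $n$ and on the control functions of $\varphi$.
\item[(b)] Two augmentation-preserving chain maps controlled by $\varphi$ are joined by a chain homotopy controlled by $\varphi$. If $E'$ has dimension $d$, they therefore agree on $d$-cycles.
\end{itemize}

\begin{lem}\label{lem4_3}
Let $\varphi : \Z^d \to G$ be a coarse embedding.
\begin{itemize}
\item[(1)] The cycle $z(\varphi) = \varphi_\#[\R^d]$ is the unique non-zero $d$-cycle of $\Omega$ whose support is near $\varphi(\Z^d)$.
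\item[(2)] The Hausdorff distance between $\varphi(\Z^d)$ and the support of $z(\varphi)$ is bounded in terms of $n$ and the control functions of $\varphi$.
\item[(3)] The set $\varphi(\Z^d)$ is near exactly one piece $Y(\varphi)$, and $z(\varphi)$ lies in $\Omega_{Y(\varphi)}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $E \subset \Omega$ consist of the cells whose vertices are within distance $r$ of $\varphi(\Z^d)$, where $r$ is large enough for $E$ to carry the image of $\varphi_\#$.
For each vertex $x$ of $E$ choose $\chi(x) \in \Z^d$ with $\dist(\varphi\chi(x),x) \le r$.
Then $\chi$ is a coarse embedding, $\chi \varphi$ is close to the identity, and $\varphi \chi$ is close to the inclusion.
Extend $\chi$ to a chain map $\chi_\#$ from $E$ to $\R^d$.
By (b),
\[
\chi_\# z(\varphi) = [\R^d]\,, \qquad \varphi_\# \chi_\# z = z \quad \text{for every $d$-cycle $z$ of $E$}\,.
\]
The only $d$-cycles of $\R^d$ are $0$ and $[\R^d]$, and $r$ can be arbitrarily large.
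This proves (1).

Now take $r$ depending only on $n$ and the control functions.
The first equality shows that every point of $\Z^d$ is at uniformly bounded distance from the $\chi$-image of the support of $z(\varphi)$.
Applying $\varphi$ gives (2).

By Lemma \ref{lem4_2} and (1), each $z(\varphi)_Y$ is either $0$ or $z(\varphi)$.
So $z(\varphi)$ lies in a single $\Omega_Y$, and $\varphi(\Z^d)$ is near $Y$ by (2).
Suppose that $\varphi(\Z^d)$ is near a piece $Y'$.
Then $\varphi$ is close to a coarse embedding $\varphi'$ with values in $Y'$.
Since $\Omega_{Y'}$ is contractible, we can choose $\varphi'_\#$ with values in $\Omega_{Y'}$.
By (1), $z(\varphi) = z(\varphi')$ lies in $\Omega_{Y'}$, hence $Y'=Y$.
\end{proof}

\begin{lem}\label{lem4_4}
Let $F$ be the free group on $a,b$, and let $\varphi : F \times \Z^{d-1} \to G$ be a coarse embedding.
Then the images of $\langle a \rangle \times \Z^{d-1}$ and $\langle b \rangle \times \Z^{d-1}$ are near the same piece.
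\end{lem}

\begin{proof}
Extend $\varphi$ to a controlled chain map on the product of the Cayley tree of $F$ and $\R^{d-1}$.
For a line $L$ of the tree, let $z_L$ be the image of $[L \times \R^{d-1}]$.
By Lemma \ref{lem4_3} it is non-zero and lies in $\Omega_{Y_L}$ for a single piece $Y_L$.
If $L_1,L_2,L_3$ are the three lines of an infinite tripod, then $z_{L_1} + z_{L_2} + z_{L_3} = 0$.
Subcomplexes of distinct pieces share no $d$-cell, so $Y_{L_1} = Y_{L_2} = Y_{L_3}$.
The line $\{a^k \mid k \ge 0\} \cup \{b^k \mid k \ge 0\}$ lies in a tripod with the axis of $a$, and in another with the axis of $b$.
The lemma follows.
\end{proof}

Fix $N_0 \ge 1$ such that the $N_0$-th power of every element of $M_n$ lies in $A_n$.
A pants decomposition $\PP$ of $\Sigma_n$ has $d$ curves.
The $N_0$-th powers of the Dehn twists about these curves generate a subgroup $\Lambda_\PP \simeq \Z^d$ of $A_n = G_C$.

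\begin{proof}[Proof of Proposition \ref{prop4_1}]
For $g \in G_C$ let $Y(g,\PP)$ be the piece near which $\varphi(g\Lambda_\PP)$ lies.
Suppose that $\PP$ and $\PP'$ differ by an elementary move, which replaces a curve by another one meeting it twice.
The twists about these two curves generate a free group of rank two \cite[Theorem 3.14]{FaMa}, which commutes with the twists about the other $d-1$ curves.
So $\Lambda_\PP$ and $\Lambda_{\PP'}$ generate a copy of $F \times \Z^{d-1}$, and $Y(g,\PP) = Y(g,\PP')$ by Lemma \ref{lem4_4}.
Any two pants decompositions are joined by elementary moves \cite{HLS}, so $Y(g) = Y(g,\PP)$ does not depend on $\PP$.

Let $s \in C$, and choose $\PP$ containing $c_s$.
Then $s$ commutes with $\Lambda_\PP$, so $gs\Lambda_\PP = g\Lambda_\PP s$ is near $g\Lambda_\PP$, and $Y(gs) = Y(g)$.
Hence $Y = Y(g)$ does not depend on $g$.
For a fixed $\PP$, the maps $\Lambda_\PP \to G$, $h \mapsto \varphi(gh)$, have common control functions.
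By Lemma \ref{lem4_3}(2), the distance from $\varphi(g)$ to $Y$ is thus bounded independently of $g$.
Uniqueness follows from Lemma \ref{lem4_3}(3).
\end{proof}

\section{From pieces to automorphisms}\label{sec5}

Let $C, C' \in \CC$.
We call an isomorphism $\theta : G_C \to G_{C'}$ \emph{elementary} if there are a bijection $s \mapsto s'$ from $C$ to $C'$ and a sign $\varepsilon$ such that $\theta(s) = (s')^\varepsilon$ for all $s \in C$.
This bijection preserves the Coxeter matrix.

\begin{prop}\label{prop5_1}
Suppose given, for each $C \in \CC$, an element $y_C \in G$, a cycle $C' \in \CC$ and an elementary isomorphism $\theta_C : G_C \to G_{C'}$, such that:
\begin{itemize}
\item[(a)] the pieces $v_C = y_C G_{C'}$ are pairwise distinct,
\item[(b)] for some $N \ge 1$ and every $s \in \GS$, the twist $a_s = y_C\, \theta_C(s)^N y_C^{-1}$ is the same for all the cycles $C$ containing $s$.
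\end{itemize}
Then there exist $y \in G$ and $q \in Q$ such that $y_C = y$ and $\theta_C = q|_{G_C}$ for all $C \in \CC$.
\end{prop}

We keep these hypotheses until the end of the section.
We view the $v_C$ as vertices of $X$, and we determine the hyperplanes that separate them.
Note that $a_s$ fixes $v_C$ whenever $s \in C$.
The vectors $[a_s]$, $s \in C$, are up to sign the vectors $y_C e_t$, $t \in C'$.
For $s \in C$ we set $w_{C,s} = y_C\, \theta_C(G_{C \setminus s})$, a vertex just below $v_C$.

\begin{lem}\label{lem5_2}
Let $H$ be a hyperplane and let $s \in C \in \CC$.
If $a_r$ preserves $H$ for all $r \in C \setminus s$, then $H$ is dual to the edge $[w_{C,s},v_C]$.
In particular, $v_C \in H^+$ in this case.
No hyperplane is preserved by all the $a_r$ with $r \in C$.
\end{lem}

\begin{proof}
Take a shortest path from $v_C$ to the other side of $H$.
By Lemma \ref{lem3_8}(2) it is fixed by the $a_r$, $r \in C \setminus s$.
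Its first edge goes down, and ends at $w_{C,s}$ by Lemma \ref{lem3_6}(1).
A second edge would go down too, to a vertex of rank $n-2$.
This is impossible by (\ref{eq3_1}), because the $n-1$ vectors $[a_r]$ are independent.
So the path is the edge $[w_{C,s},v_C]$.
The last assertion follows, since these edges have different types for different $s$.
\end{proof}

The next lemma is needed only for four strands.

\begin{lem}\label{lem5_3}
Suppose that $n=4$.
Let $Z$ be a cycle of length $3$ and let $l$ be the index not visited by $Z$.
Let $H$ be a hyperplane preserved by $a_r$ for every arrow $r$ that starts or ends at $l$.
Then $v_C \in H^-$ for at least one of the three cycles $C \in \CC$ that contain two arrows of $Z$.
\end{lem}

\begin{proof}
Let $C = \{s_1,s_2,r_1,r_2\}$ be one of these cycles, with $s_1,s_2 \in Z$, and suppose that $v_C \in H^+$.
The arrows $r_1,r_2$ are consecutive and meet at $l$.
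So $a_{r_1}$ and $a_{r_2}$ preserve $H$, and $\omega([a_{r_1}],[a_{r_2}]) = \pm 1$.
They fix a shortest path from $v_C$ to $H^-$, whose last edge goes down.

We claim that all the edges of this path go down.
Otherwise, let $w = gG_T$, with $T \subset C'$, be the origin of the first edge that goes up, and let $u$ be its end.
By (\ref{eq3_1}), $\omega$ does not vanish on $V_T$.
By Lemma \ref{lem3_3}(1), $|T| \neq 3$, since the path does not backtrack.
So $T$ is a path of length $2$.
The vertex $u$ is at distance $3$ from $v_C$, hence is not below $v_C$.
As $n=4$, the only remaining possibility is $u = gG_{T'}$, where $T'$ is the cycle of length $3$ that contains $T$.
The set $T'$ is maximal among free of infinity subsets, so the path continues down to a vertex $w' \neq w$.
By Lemma \ref{lem3_6}(2), the group $\langle a_{r_1}, a_{r_2} \rangle$, which fixes $w$ and $w'$, is virtually cyclic.
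But no non-trivial powers of $a_{r_1}$ and $a_{r_2}$ commute.
This proves the claim.

It follows that the type of $H$ belongs to $C'$.
Modulo $2$ we have $\sum_{s \in C} [a_s] \equiv y_C \eta_{C'} = \eta_{C'}$.
By Lemma \ref{lem3_8}(4), $\ell_H([a_{s_1}]) + \ell_H([a_{s_2}])$ is therefore odd.
This cannot hold for all three pairs $\{s_1,s_2\} \subset Z$.
\end{proof}

\begin{lem}\label{lem5_4}
Let $H$ be a hyperplane that separates two of the vertices $v_C$.
Then there is $s \in \GS$ such that $v_C \in H^+$ if and only if $s \in C$.
Moreover, $H$ is dual to $[w_{C,s},v_C]$ for every $C$ containing $s$.
\end{lem}

\begin{proof}
Suppose that $a_s$ does not preserve $H$.
By Lemma \ref{lem3_8}(1), the vertices $v_C$ with $s \in C$ all lie on the same side of $H$.
According to this side, we split the set of such $s$ as $\GS^+ \sqcup \GS^-$.
Lemma \ref{lem5_2} gives:
\begin{itemize}
\item if $v_C \in H^+$, then $C$ meets $\GS^+$ and misses $\GS^-$,
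\item if $v_C \in H^-$, then $C$ contains at least two elements of $\GS^-$ and misses $\GS^+$.
\end{itemize}
Both cases occur.
If we show that $\GS^+$ is a singleton $\{s\}$, then the lemma follows from these two properties and Lemma \ref{lem5_2}.
So suppose that $|\GS^+| \ge 2$.

By Lemma \ref{lem3_3}(2), $m_{s,t} = \infty$ for all $s \in \GS^+$ and $t \in \GS^-$.
Let $I(t_1,t_2)$ be the set of $s \in \GS$ with $m_{s,t_1} = m_{s,t_2} = \infty$.
For distinct indices, a direct check gives
\[
I(\delta_{i,j},\delta_{k,l}) = \{ \delta_{i,l}, \delta_{k,j} \}\,, \qquad
I(\delta_{i,j},\delta_{j,k}) = \{ \delta_{i,k}, \delta_{k,j}, \delta_{j,i} \}\,.
\]
Choose distinct $t_1,t_2 \in \GS^-$ in a common Hamiltonian cycle.
They are disjoint or consecutive, and $\GS^+ \subset I(t_1,t_2)$.

Suppose that $t_1 = \delta_{i,j}$ and $t_2 = \delta_{k,l}$ are disjoint.
Then $\GS^+ = \{\delta_{i,l},\delta_{k,j}\}$, hence $\GS^- = \{\delta_{i,j},\delta_{k,l}\}$.
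A Hamiltonian cycle through $\delta_{i,j}$ and $\delta_{l,k}$ contains exactly one element of $\GS^-$, a contradiction.

Suppose that $t_1 = \delta_{i,j}$ and $t_2 = \delta_{j,k}$.
Then $\GS^+$ contains at least two arrows of the cycle $Z = \{\delta_{i,k},\delta_{k,j},\delta_{j,i}\}$ and nothing else.
Hence $\GS^-$ lies in the opposite cycle $\{\delta_{i,j},\delta_{j,k},\delta_{k,i}\}$.
If $n \ge 5$, take two further indices $l,l'$.
A Hamiltonian cycle containing the path $i \to j \to l \to k \to l'$ has exactly one element in $\GS^-$, a contradiction.
If $n=4$, the arrows through the fourth index lie outside $\GS^+ \cup \GS^-$, and the three Hamiltonian cycles that contain two arrows of $Z$ all meet $\GS^+$.
This contradicts Lemma \ref{lem5_3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop5_1}]
In Lemma \ref{lem5_4} the hyperplane $H$ and the generator $s$ determine each other.
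We write $H = H_s$, and we first show that $H_s$ exists for every $s \in \GS$.
Choose $C_1 \in \CC$ containing $s$.
Remove from $C_1$ three arrows, one of them $s$, and join the three resulting paths in the opposite cyclic order.
We get $C_2 \in \CC$ such that the symmetric difference $C_1 \triangle C_2$ has six elements and contains $s$.
The hyperplanes that separate $v_{C_1}$ from $v_{C_2}$ are of the form $H_t$ with $t \in C_1 \triangle C_2$.
There are at least six of them, by (a) and Lemma \ref{lem3_8}(3).
So $H_s$ is one of them.

Since $(n-1)! > 2(n-2)!$, any two generators are avoided by some Hamiltonian cycle.
So the half-spaces $H_s^-$, $s \in \GS$, and the convex hull of $\{v_C \mid C \in \CC\}$ pairwise intersect.
By the Helly property they have a common vertex $o$.
As $o$ lies in the convex hull, a hyperplane that separates $o$ from some $v_C$ separates two of these vertices.
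Thus the hyperplanes that separate $o$ from $v_C$ are exactly the $n$ hyperplanes $H_s$, $s \in C$, and a geodesic from $o$ to $v_C$ crosses each of them upward.
So $o$ has rank zero, that is, $o = \{y\}$ for some $y \in G$.
A geodesic from $o$ to $w_{C,s}$ also goes only up, hence $y \in w_{C,s}$ for all $s \in C$.
By Theorem \ref{thm3_2},
\[
y_C^{-1} y \in \bigcap_{t \in C'} G_{C' \setminus t} = \{1\}\,.
\]
So $y_C = y$ for all $C$.

Let $s'$ be the type of $H_s$.
For $C$ containing $s$, the hyperplane $H_s$ is dual to $[w_{C,s},v_C]$, so $\theta_C(s) = (s')^{\pm 1}$.
By (b) the sign depends only on $s$.
It is constant on each Hamiltonian cycle, hence constant by Lemma \ref{lem3_3}(2).
The edge $[w_{C,s},v_C] = [yG_{C' \setminus s'}, yG_{C'}]$ is parallel to the edge $[\{y\}, yG_{\{s'\}}]$, so $s'$ determines $H_s$.
Thus $s \mapsto s'$ is a permutation of $\GS$.
By Lemma \ref{lem3_3}(2) it preserves the labels $2$ and $3$, and therefore the whole Coxeter matrix.
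By Lemma \ref{lem3_3}(3) it is induced by an element of $\SSS_n \times \langle \zeta_1 \rangle$.
Composing with $\zeta_2$ if the sign is negative, we obtain $q$.
\end{proof}

\section{From coarse embeddings to automorphisms}\label{sec6}

We will use the following remark twice.
If $a,b,g,h \in G$ and $\dist(a^k g, b^k h)$ is bounded for $k \ge 0$, then $a^{-k}b^k$ takes finitely many values, so $a$ and $b$ have a common power $a^k = b^k$ with $k \ge 1$.

\begin{lem}\label{lem6_1}
If two elements of $\EVB_n$ are close on some piece, then they are equal.
\end{lem}

\begin{proof}
We may assume that the piece is $G_C$ and that one element is the identity.
Let the other be $x \mapsto g\, q(x)$.
It sends $G_C$ to a piece near $G_C$, hence to $G_C$ by Proposition \ref{prop4_1}.
For $r \in C$, the remark above gives $k \ge 1$ with $g\, q(r)^k g^{-1} = r^k$.
So, for $s \in C$, the facet $g\, q(G_{C \setminus s})$ is stabilized by a non-trivial power of each $r \in C \setminus s$.
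By Lemma \ref{lem3_6}(1) it equals $G_{C \setminus s}$.
Hence $q(s) = s^{\pm 1}$ and $g \in \bigcap_{s \in C} G_{C \setminus s} = \{1\}$.
Now $q(s)^k = s^k$ gives $q(s) = s$ for all $s \in C$.
The only element of $Q$ that fixes all the arrows of a Hamiltonian cycle is the identity.
\end{proof}

Let $f : G \to G$ be a coarse embedding, and let $x \in G$ and $C \in \CC$.
By Proposition \ref{prop4_1} there are a piece $yG_{C'}$ and a coarse embedding $f_0 : G_C \to G_{C'}$ such that $h \mapsto f(xh)$ is close to $h \mapsto y f_0(h)$ on $G_C$.
We identify both $G_C$ and $G_{C'}$ with $A_n \subset M_n$.
We say that $f$ is \emph{piecewise geometric} if every such map $f_0$ is close, in $M_n$, to $h \mapsto \mu h$ for some $\mu \in M_n$.

\begin{prop}\label{prop6_2}
Let $f : G \to G$ be a piecewise geometric coarse embedding.
Then $f$ is at distance at most $D$ from an element of $\EVB_n$, where $D$ depends only on $n$ and the control functions of $f$.
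\end{prop}

\begin{proof}
Since $A_n$ has finite index in $M_n$, each $f_0$ is coarsely surjective.
So $f$ sends each piece to a set at finite Hausdorff distance from a piece.
Distinct pieces give distinct pieces, because no piece is near another.

Fix $x \in G$.
For each $C \in \CC$ choose $y_C$, $C'$ and $\mu_C$ as above for the piece $xG_C$.
The pieces $v_C = y_C G_{C'}$ are pairwise distinct.
Let $N$ be a multiple of $N_0$.
For $s \in C$ we view $\mu_C s^N \mu_C^{-1} \in A_n$ as an element of $G_{C'}$, and we set
\[
a_{C,s} = y_C\, (\mu_C s^N \mu_C^{-1})\, y_C^{-1} \in G\,.
\]
Since $\mu_C s^{Nk} = (\mu_C s^N \mu_C^{-1})^k \mu_C$, the distance between $f(xs^{Nk})$ and $a_{C,s}^k y_C$ is bounded independently of $k$.
So, for $s$ fixed, the elements $a_{C,s}$ have a common power.
After replacing $N$ by a multiple, we may assume that $a_s = a_{C,s}$ does not depend on $C$.

Each $s$ lies in at least two Hamiltonian cycles, so $a_s$ fixes at least two of the vertices $v_C$.
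By Lemma \ref{lem3_8}(1), $a_s$ fixes an edge at $v_C$ whenever $s \in C$.
In other words, $\mu_C s^N \mu_C^{-1}$ stabilizes a facet.
Lemma \ref{lem3_6}(3) gives $\mu_C = g\nu$ with $g \in A_n$ and $\nu \in J_n$.
The class $\nu$ permutes the arcs of the unit circle, so conjugation by $\nu$ is an elementary isomorphism $\theta_C : G_C \to G_{C'}$.
We have $\mu_C h = g\, \theta_C(h)\, \nu$.
We replace $y_C$ by $y_C g$.
Then $h \mapsto f(xh)$ is close to $h \mapsto y_C\, \theta_C(h)$ on $G_C$, and $a_s = y_C\, \theta_C(s)^N y_C^{-1}$.

Proposition \ref{prop5_1} now provides $y \in G$ and $q \in Q$ such that the element $\Phi_x : xh \mapsto y\, q(h)$ of $\EVB_n$ is close to $f$ on every piece containing $x$.
For $s \in \GS$, the points $x$ and $xs$ lie in a common piece, so $\Phi_x = \Phi_{xs}$ by Lemma \ref{lem6_1}.
Hence $\Phi = \Phi_x$ does not depend on $x$.

It remains to get a uniform bound.
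The map $f' = \Phi^{-1} \circ f$ has the same control functions as $f$ and is close to the identity on each piece.
Fix $C \in \CC$ and two pants decompositions of $\Sigma_n$ with no common curve.
The associated subgroups $\Lambda_1, \Lambda_2 \subset G_C$ intersect trivially \cite[Lemma 3.17]{FaMa}.
Let $x \in G$.
The maps $h \mapsto f'(xh)$ and $h \mapsto xh$ are close on $\Lambda_i$, so they define the same cycle by Lemma \ref{lem4_3}(1).
By Lemma \ref{lem4_3}(2), $x^{-1}f'(x)$ lies in the $R$-neighborhoods of $\Lambda_1$ and of $\Lambda_2$, where $R$ depends only on $n$ and the control functions.
These two neighborhoods have finite intersection, since $\Lambda_1 \cap \Lambda_2 = \{1\}$.
This bounds $\dist(x,f'(x))$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2_1}]
We may assume that $f$ is a quasi-isometry of $G$, with quasi-inverse $\bar f$.
By Theorem \ref{thm3_2}, each $f_0$ is a quasi-isometric embedding.
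Let $Y$ be a piece.
By Proposition \ref{prop4_1}, $f(Y)$ is near a piece $Y'$, and $\bar f(Y')$ is near a piece $Y''$.
Then $Y$ is near $Y''$, so $Y''=Y$, and $Y'$ is near $f(Y)$.
Thus each $f_0$ is a quasi-isometry of $A_n$, and so defines a quasi-isometry of $M_n$.
By Theorem \ref{thm3_5}(1), $f$ is piecewise geometric.
We conclude by Proposition \ref{prop6_2} and Lemma \ref{lem6_1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2_2}]
If $m=n$, we may assume that $f$ maps $G$ to $G$.
Each $f_0$ is a quasi-isometric embedding by Theorem \ref{thm3_2}.
So $f$ is piecewise geometric by Theorem \ref{thm3_5}(2), and Proposition \ref{prop6_2} applies.

Suppose that $m<n$.
By Theorem \ref{thm3_2}, $\KB_m$ is the isometrically embedded subgroup $G_T$, where $T = \{\delta_{i,j} \mid i,j \le m\}$.
So $f$ gives a quasi-isometric embedding of $G$ into itself with image in $G_T$.
By the previous case it is coarsely surjective, hence $G_T$ has finite index in $G$.
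But no non-trivial power of $\delta_{1,n}$ lies in $G_T$, by (\ref{eq3_1}).
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2_3}]
The subgroup $K_0 = G \cap \psi^{-1}(G)$ has finite index in $G$.
Choose representatives $g_i$ of its right cosets, and set $f(kg_i) = \psi(k)$ for $k \in K_0$.
Then $f : G \to G$ is a coarse embedding, and $f(kx) = \psi(k) f(x)$ for all $k \in K_0$ and $x \in G$.

Let $xG_C$ be a piece and let $yG_{C'}$ be the piece near which $f(xG_C)$ lies.
The subgroup $B = G_C \cap x^{-1}K_0x$ has finite index in $G_C$.
For $h \in B$, the element $\psi(xhx^{-1})$ preserves $f(xG_C)$, hence preserves $yG_{C'}$ by the uniqueness in Proposition \ref{prop4_1}.
So $\psi_0(h) = y^{-1}\psi(xhx^{-1})y$ defines an injective homomorphism $\psi_0 : B \to G_{C'}$.
Since $f(xh) = y\, \psi_0(h)\, y^{-1} f(x)$, the map $f_0$ is close to $\psi_0$ on $B$.
By Theorem \ref{thm3_5}(3), $\psi_0$ is the conjugation by some $\mu \in M_n$.
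So $f_0$ is close to $h \mapsto \mu h$ on $B$, and therefore on $G_C$.
Thus $f$ is piecewise geometric, and it is close to some $\Phi \in \EVB_n$ by Proposition \ref{prop6_2}.

We return to the action on $\VB_n$.
The map $\Phi$ is close to $\psi$ on $K_0$, hence on $K$.
For $k \in K$, the elements $\psi(k)\Phi$ and $\Phi k$ of $\EVB_n$ are both close on $K$ to the map $x \mapsto \psi(kx)$.
As $K$ has finite index, they are close on $\VB_n$, and Lemma \ref{lem6_1} gives $\psi(k) = \Phi k \Phi^{-1}$.
Conversely, any $\Phi$ with this property satisfies $\Phi(k) = \psi(k)\, \Phi(1)$, so it is close to $\psi$ on $K$.
It is therefore unique by Lemma \ref{lem6_1}.
\end{proof}

\end{document}
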